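\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\near}{\mathrm{near}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\w}{\mathsf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}
\title[Finite-time breakdown of a moving contact line]{Finite-time breakdown of the moving contact line in thin-film flow with Navier slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
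At an advancing contact line, classical solutions of the thin-film equation with Navier slip and zero contact angle vanish like the distance to the power $3/2$. For the porous-medium equation, the corresponding behavior persists once the interface has started to move. We prove that for thin films it can break down in finite time. We construct infinitely many backward self-similar solutions, and from each of them a compactly supported droplet, whose contact line is regular and advancing up to a time at which its speed tends to zero and the exponent $3/2$ jumps to a value close to $2$. The profiles are trajectories of a four-dimensional dynamical system that pass slowly through a Hopf bifurcation. They are selected by the cancellation of two exponentially small oscillations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider the free-boundary problem
\begin{subequations}\label{tfe}
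\begin{align}
\partial_t h+\partial_z(h^2\partial_z^3h)&=0&&\text{for }z>Z(t),\\
h=\partial_zh&=0&&\text{at }z=Z(t),\\
h\,\partial_z^3h&\to\dot Z(t)&&\text{as }z\searrow Z(t).
\end{align}
\end{subequations}
Here $h$ is the height of a viscous film that completely wets a solid, and $Z$ is its left contact line. This is the case $n=2$ of the thin-film equation with mobility $h^n$. It arises from Navier's slip condition, the standard remedy for the no-slip paradox \cite{HS}.

Slip allows the contact line to move, but the film is not smooth there. In terms of the speed $V:=-\dot Z$, one expects
\begin{equation}\label{reg}
h(t,Z(t)+x)=\sqrt{\tfrac83V(t)}\;x^{3/2}\,(1+o(1))\quad\text{as }x\searrow0,\qquad V(t)>0.
\end{equation}
For source-type self-similar solutions this goes back to Bernis, Peletier, and Williams \cite{BPW}. Giacomelli, Gnann, and Otto \cite{GGO} showed that the correction is analytic in $x$ and $x^\beta$, where
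\[
\beta:=\tfrac14(\sqrt{13}-1).
\]
Ben Belgacem, Gnann, and Kuehn \cite{BGK} derived expansions of this kind from invariant manifolds, for a wide range of mobilities, contact angles, and dimensions. They regard the source-type solution as a model for general solutions. This view is confirmed for small perturbations of traveling waves, for which \eqref{reg} holds at all times \cite{GGKO,G,GW}.

For large data, weak solutions exist globally and their support does not shrink \cite{BF,BBD,BP}. Much is known about when a contact line starts to move \cite{BKL,F,DF}. The question left open is whether a regular advancing contact line remains regular. For the one-dimensional porous-medium equation it does: after the waiting time the interface never stops and is analytic \cite{K,A}. The proofs use the comparison principle, which \eqref{tfe} lacks. Recent work on the thin-film equation establishes finite-time rupture for $0<n<1$ \cite{Rup}, positivity for $n\ge87/38$ \cite{Pos}, and uniqueness under structural assumptions at the contact line \cite{TC}. We are not aware of an earlier result on singularity formation at a moving contact line with Navier slip.

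We answer the question in the negative. In non-technical terms, our results are the following.
\begin{itemize}
\item Problem \eqref{tfe} has infinitely many backward self-similar solutions that satisfy \eqref{reg} for $t<0$ and lose this property at $t=0$ (Theorem~\ref{th:ss}). The speed of the contact line tends to zero, and the limiting film vanishes like $x^{2-\eps}$.
\item Each of these singularities occurs for a compactly supported droplet without any forcing (Theorem~\ref{th:drop}). Hence classical solutions can break down in finite time, although the film stays smooth and positive inside its support.
\end{itemize}

Section~\ref{sec:trafo} introduces the dynamical system, and Section~\ref{sec:results} states the results. Sections~\ref{sec:local} and~\ref{sec:limit} study the trajectories that leave the contact line, and Section~\ref{sec:far} those that have the right behavior at infinity. We match them in Section~\ref{sec:global} and construct the droplets in Section~\ref{sec:drop}.

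\section{Transformations}\label{sec:trafo}
For $\eps>0$ and $t<0$ we make the ansatz
\begin{equation}\label{ansatz}
h(t,z)=\sqrt b\,(-t)^{(2-\eps)b}H(\eta),\qquad \eta=\frac z{(-t)^b},\qquad b:=\frac1{2\eps},\qquad Z(t)=(-t)^b.
\end{equation}
It leads to $(H^2H_{\eta\eta\eta})_\eta+\eta H_\eta-(2-\eps)H=0$. Integrating from the contact line gives
\begin{equation}\label{ode}
H^2H_{\eta\eta\eta}=(3-\eps)M-\eta H\quad\text{for }\eta>1,\qquad M:=\int_1^\eta H.
\end{equation}
For $\eps=\frac12$ one solution is the traveling wave $\sqrt{8/3}\,(\eta-1)^{3/2}$. We are interested in small $\eps$, and we also consider \eqref{ode} for $\eps=0$.

Let primes denote derivatives in $s:=\log\eta$, and set
\[
W:=\frac H{\eta^2},\qquad u_1:=\frac{H^2H_{\eta\eta\eta}}{\eta^3},\qquad u_2:=\frac{2H}{\eta^2}-\frac{H_\eta}\eta,\qquad u_3:=\frac{H_\eta}\eta-H_{\eta\eta}.
\]
We obtain the autonomous system
\begin{equation}\label{dyn}
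W'=-u_2,\qquad u'=A(W)u-\eps W\begin{pmatrix}1\\0\\0\end{pmatrix},\qquad A(W):=\begin{pmatrix}-3&1&0\\0&-2&1\\-W^{-2}&0&-1\end{pmatrix}.
\end{equation}
For $\eps=0$ it has the line of equilibria $\{u=0\}$, which corresponds to parabolas.

The eigenvalues of $A(W)$ solve
\[
P(\lambda):=(\lambda+1)(\lambda+2)(\lambda+3)=\nu,\qquad\nu:=-W^{-2}.
\]
We shall need complex $W$. For $\nu\notin[-\frac2{3\sqrt3},\infty)$ write $\nu=\frac2{3\sqrt3}\cosh3\vartheta$ with $\Re\vartheta>0$ and $0<\Im\vartheta<\frac{2\pi}3$. The roots $\lambda_+,\lambda_0,\lambda_-$ are the values of $-2+\frac2{\sqrt3}\cosh(\cdot)$ at $\vartheta$, $\vartheta+\frac{2\pi i}3$, $\vartheta-\frac{2\pi i}3$, respectively. Therefore
\begin{equation}\label{roots}
\Im\lambda_+>0>\Im\lambda_-,\qquad|\arg(-\lambda_0)|<\tfrac\pi3,\qquad\Re\lambda_+>-2\ \text{ if }\Im\nu\ge0.
\end{equation}
The eigenvectors are $e_j:=\big((\lambda_j+3)^{-1},1,\lambda_j+2\big)^\top$. For real $W$ with $0<W^2<\frac32\sqrt3$ we have
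\begin{equation}\label{realroots}
\lambda_0<-3,\qquad\lambda_\pm=-2+r\pm i\sqrt{3r^2-1},\quad\text{where } W^{-2}=2r(4r^2-1),\ r>\tfrac1{\sqrt3}.
\end{equation}
For real $W$, the matrix $A(W)$ is stable exactly if $W^2>\frac1{60}$.

Finally, we introduce the slow variable $Y$ and amplitudes $a=(a_+,a_-,a_0)$ by
\begin{equation}\label{slow}
\omega:=6W^2,\qquad Y:=-\tfrac12(\log\omega+\omega),\qquad u=\frac{\eps W}{1+\omega}\Big(U+\sum_ja_je_j\Big),
\end{equation}
where $U:=(-\frac\omega3,1,2)^\top$. Note that $AU=(1+\omega,0,0)^\top$. With $\Sigma:=a_++a_-+a_0$ we find $Y'=\eps(1+\Sigma)$. If $\Sigma\ne-1$, we may take $Y$ as the independent variable and denote its derivative by a dot:
\begin{equation}\label{amp}
\eps\dot a_j=\frac{\lambda_ja_j}{1+\Sigma}+\eps\Big(g_j+\sum_lG_{jl}a_l\Big).
\end{equation}
The coefficients are defined by
\begin{equation}\label{coeff}
\sum_jg_je_j=\kappa U-\dot U,\qquad\sum_jG_{jl}e_j=\kappa e_l-\dot e_l,\qquad\kappa:=\frac{1-\omega}{(1+\omega)^2}.
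\end{equation}

\section{Main results and discussion}\label{sec:results}
\subsection{Notation}
We write $f\lesssim g$ if $f\le Cg$ with a constant that is independent of the small and large parameters at hand, and $f\sim g$ if $f\lesssim g\lesssim f$. The letter $c$ denotes small positive constants of the same kind. We call a solution of \eqref{tfe} \emph{regular} on a time interval if it is smooth and positive inside its support, $Z\in C^1$, and \eqref{reg} holds at every time.

\subsection{Main results}
\begin{theorem}\label{th:ss}
There is a sequence $\eps_j\sim1/j$ in $(0,\frac12)$ such that, for $\eps=\eps_j$, equation \eqref{ode} has a smooth positive solution on $(1,\infty)$ with
\begin{align*}
H&=\sqrt{8/3}\;x^{3/2}\big(1+v(x,Bx^\beta)\big)&&\text{for small }x=\eta-1>0,\\
H&=A_\infty\,\eta^{2-\eps}(1+o(1))&&\text{as }\eta\to\infty.
\end{align*}
Here $B\in\R$, $A_\infty>0$, and $v$ is analytic with $v(0,0)=0$. The function \eqref{ansatz} is a regular solution of \eqref{tfe} for $t<0$, with $V(t)=b(-t)^{b-1}$. For $z>0$ it extends smoothly to $t=0$, and $h(0,z)=\sqrt b\,A_\infty z^{2-\eps}$.
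\end{theorem}

\begin{theorem}\label{th:drop}
Let $\eps=\eps_j$ and $k\in\N$. There are $T,\sigma>0$ and a regular solution $h$ on $[-T,0)$ which is even in $z$, has support $[Z(t),-Z(t)]$, and satisfies $Z\in C^{k+1}([-T,0))$. It stays smooth and positive inside its support up to $t=0$, and
\begin{align*}
V(t)&=b(-t)^{b-1}\big(1+O((-t)^\sigma)\big)&&\text{as }t\nearrow0,\\
h(0,Z(0)+x)&=\sqrt b\,A_\infty x^{2-\eps}(1+o(1))&&\text{as }x\searrow0.
\end{align*}
In particular, $h$ cannot be continued to $t=0$ as a regular solution.
\end{theorem}

\subsection{Discussion}
For small $\eps$, a trajectory that leaves the contact line is attracted by the line $\{u=0\}$ and then drifts along it towards $W=0$. At $W^2=\frac1{60}$ it passes a Hopf bifurcation, after which an oscillation normally grows and throws it off. We need trajectories for which this does not happen. The oscillation has two exponentially small sources. One is the remnant of the initial approach to the line. The other is generated at the complex singularity $\omega=-1$ of the slow flow. We make the two cancel: equality of the moduli determines $B$, and opposition of the phases selects the values $\eps_j$.

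Delayed passage through a Hopf bifurcation and its relation to complex singularities are due to Shishkova and Neishtadt \cite{S,N}. Matching near such a singularity follows the idea of Kruskal and Segur \cite{KS}. Formal exponential asymptotics were used in \cite{CTW} to select self-similar profiles for rupture driven by van der Waals forces. In Section~\ref{sec:drop} we use mass coordinates (cf.\ \cite{MMT}), weights as in \cite{GGKO}, and Kondrat'ev's approach to conical points \cite{Ko}.

Our solutions are special, and we expect them to be unstable. We make no claim about generic data or about $n\ne2$.

\section{Local analysis at the contact line}\label{sec:local}
\begin{lemma}\label{lem:local}
There is a function $v(x_1,x_2;\eps)$, analytic near $x_1=x_2=\eps=0$, with $v(0,0;\eps)=0$ and $\partial_{x_2}v(0,0;\eps)=1$, such that
\[
H=\sqrt{8/3}\;x^{3/2}\big(1+v(x,Bx^\beta;\eps)\big),\qquad x=\eta-1,
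\]
solves \eqref{ode} for every $B\in\R$ and small $x>0$.
\end{lemma}
\begin{proof}
We argue as in \cite{GGO,BGK}. Set $H=x^{3/2}F$, $Q=M/(xH)$, and $D=x\partial_x$. Then \eqref{ode} becomes
\[
F\,(D+\tfrac32)(D+\tfrac12)(D-\tfrac12)F=-1-x+(3-\eps)xQ,\qquad DQ=1-Q\big(\tfrac52+DF/F\big).
\]
This is an analytic autonomous system for $(x,Q,F,DF,D^2F)$, with the equilibrium $(0,\frac25,\sqrt{8/3},0,0)$. Its eigenvalues are $1$, $-\frac52$, and the roots of $(\lambda+1)(\lambda^2+\frac12\lambda-\frac34)$. The unstable ones are $1$ and $\beta$, and they are non-resonant. By Poincar\'e's theorem, the flow on the unstable manifold is linear in analytic coordinates $(x,x_2)$, which depend analytically on $\eps$. Its trajectories with $x>0$ are given by $x_2=Bx^\beta$.
\end{proof}

We continue these solutions as long as $H>0$. In the rest of this section, $\eps=0$. Let $(1,\eta_1)$, with $\eta_1\le\infty$, be the maximal interval on which $u_2<0$, that is, on which $W$ increases. Set
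\[
W_1(B):=\sup_{(1,\eta_1)}W,\qquad\Pi:=HH_{\eta\eta}-\tfrac12H_\eta^2.
\]

\begin{lemma}\label{lem:first}
On $(1,\eta_1)$, and at $\eta_1$ if it is finite, we have $u_1<0$, $-1\le\Pi_\eta<0$, and $-x\le\Pi<0$. If $W_1^2>\frac9{32}$, then $\eta_1\ge4$. Moreover, $W_1\to\infty$ as $B\to\infty$, and $W_1^2\le\frac9{32}$ for $-B$ large.
\end{lemma}
\begin{proof}
Since $W$ increases, $3M<\eta H$. Hence $u_1<0$ and $\Pi_\eta=3M/H-\eta<0$. As $\Pi$ vanishes at $\eta=1$, it is negative. With $g:=\sqrt H$ we have $\Pi=2g^3g_{xx}$, so $g$ is concave. This gives $3M\ge xH$, whence $\Pi_\eta\ge-1$ and $\Pi\ge-x$.

Let $g_0:=(8/3)^{1/4}x^{3/4}$ and $\psi:=g/g_0$. Then $\psi(0)=1$, and $\Pi\ge-x$ reads
\begin{equation}\label{psi}
D^2\psi+\tfrac12D\psi\ge\tfrac3{16}(\psi-\psi^{-3}).
\end{equation}
Thus $\psi$ has no local maximum larger than $1$. Once $\psi$ exceeds $1$, it is therefore nondecreasing up to $\eta_1$. The maximum of $g_0^2/\eta^2$ is $\sqrt{9/32}$, so this happens if $W_1^2>\frac9{32}$. If $\eta_1$ is finite, then $\eta g_x=g$ and $xg_x\ge\frac34g$ there, which means $\eta_1\ge4$.

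As $B\to\pm\infty$, the function $\psi$ converges in the variable $|B|^{1/\beta}x$ to a solution $\psi_\pm$ of \eqref{psi} with equality, and $\pm(\psi_\pm-1)>0$ initially. The function $\psi_+$ increases to infinity. So for large $B$, $\psi$ takes an arbitrarily large value before $\eta_1$. Then $\eta_1\ge4$ as above, and $W_1\ge W|_{\eta=4}\to\infty$.

The function $\psi_-$ decreases. Suppose that $g=g_0\psi_-$ were nondecreasing. Then it would exist globally, $\psi_-\to0$, and $g_x\ge\int_x^\infty x'/(2g^3)\,dx'$. This gives $x^{1/4}g_x\to\infty$, contradicting $g\le g_0$. Hence $g_x<0$ somewhere. For $-B$ large it follows that $\eta_1<4$, and so $W_1^2\le\frac9{32}$.
\end{proof}

\section{The limiting system}\label{sec:limit}
In this section $\eps=0$. We show that the trajectories of Lemma~\ref{lem:local} reach a definite part of the line of equilibria.

\begin{lemma}\label{lem:trap}
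If $W_1^2\ge\frac25$ or $\eta_1=\infty$, the trajectory converges to an equilibrium $(K,0)$. In the first case $W_1-\frac{13}{96W_1}\le K\le W_1$, and in particular $K^2>\frac16$. In the second case $K=W_1$.
\end{lemma}
\begin{proof}
Set $X_0:=3M/\eta^3$, $X_1:=W$, $X_2:=H_\eta/(2\eta)$, and $X_3:=H_{\eta\eta}/2$. Then $u=(X_0-X_1,\,2(X_1-X_2),\,2(X_2-X_3))$, and
\begin{equation}\label{chain}
X_0'=3(X_1-X_0),\qquad X_1'=2(X_2-X_1),\qquad X_2'=X_3-X_2,\qquad X_3'=-\frac{X_0'}{6W^2}.
\end{equation}
By the first three equations, any upper or lower bound for $X_3$ propagates to $X_2$, $X_1$, and $X_0$, provided they satisfy it initially. Likewise, if $X_3$ converges, they converge to the same limit. If $\eta_1=\infty$, then $X_3$ decreases, and it is bounded below because $X_2>0$. This settles the second case.

Let now $W_1^2\ge\frac25$ and $s_1:=\log\eta_1<\infty$. At $s_1$ we have $u_1<0=u_2$ and $u_3=u_2'\ge0$. In fact
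\begin{equation}\label{simple}
u_2'(s_1)>0,
\end{equation}
since otherwise $u_2''=-u_1/W^2>0$, and $u_2$ would be positive just before $s_1$. By Lemma~\ref{lem:first}, at $s_1$
\[
X_3=W_1+\frac\Pi{2\eta_1^2W_1}\ge W_1-\frac3{32W_1},\qquad W_1-X_0=-\frac{\Pi_\eta W_1}{\eta_1}\le\frac{W_1}4.
\]
As long as $u_1<0$, system \eqref{dyn} keeps $u_3$ and $u_2$ positive. So $X_3<X_2<W$, the function $W$ decreases, and $X_0<W$ increases. In particular $W\ge X_0(s)$ on $[s_1,s]$. The last equation in \eqref{chain} yields
\[
X_3(s_1)-X_3(s)\le\frac{X_0(s)-X_0(s_1)}{6X_0(s)^2}\le\frac{W_1-X_0(s_1)}{6W_1^2}\le\frac1{24W_1},
\]
where the second step uses $X_0(s)\le W_1\le2X_0(s_1)$. Thus
\[
X_3\ge W_{\min}:=W_1-\tfrac{13}{96W_1}\ge\tfrac{127}{192}\sqrt{2/5}>1/\sqrt6.
\]
Put $\theta:=1/(6W_{\min}^2)<1$.

If $u_1$ keeps its sign from some time on, $X_3$ is monotone, and the bounds just obtained and those below give convergence. Otherwise, at the first zero $s_2$ of $u_1$ we have $X_3<X_2<X_1=X_0$. Let $I_2:=[X_3(s_2),X_0(s_2)]\subset[W_{\min},W_1]$. Up to the next zero $s_3$ of $u_1$, \eqref{chain} shows that all $X_i$ stay in $I_2$ and that
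\[
0\le X_3-X_3(s_2)\le\theta\,|X_0-X_0(s_2)|\le\theta|I_2|.
\]
By \eqref{dyn}, $u_2$ changes sign before $u_1$ does, $u_3$ changes sign before $u_2$ does, and neither changes sign again before $s_3$. So at $s_3$ the order is reversed, $X_0=X_1<X_2<X_3$. These values span an interval $I_3\subset I_2$ with $|I_3|\le\theta|I_2|$. The same argument applies with the opposite signs, and iteration gives convergence.
\end{proof}

\begin{lemma}\label{lem:spiral}
Suppose that a trajectory of Lemma~\ref{lem:local} converges to $(K,0)$ with $0<K^2<\frac32\sqrt3$, and write $u=\sum_jd_je_j(W)$. Then $d_0/d_+\to0$ and $(\log d_+)'\to\lambda_+(K)$. In particular, $u_2$ changes sign.
\end{lemma}
\begin{proof}
We have $u\ne0$, $d_-=\bar d_+$, and $d_j'=\lambda_jd_j+O(|d|^2)$. Since $\lambda_0<\Re\lambda_+$, either $d_0/d_+\to0$ or $d_+/d_0\to0$. In the latter case $u$ eventually has the signs of $\pm e_0$, that is, $\pm(-,+,-)$. In backward time, the system for $(-u_1,u_2,-u_3)$ is cooperative, so these signs persist back to the contact line. But there $u_1$ and $u_2$ are both negative.
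\end{proof}

\begin{proposition}\label{prop:range}
There is an interval $[B_1,B_2]$ on which the trajectories converge to $(K(B),0)$, where $K$ is continuous and
\[
\tfrac25=K(B_1)^2\le K(B)^2\le K(B_2)^2=\tfrac8{15}.
\]
\end{proposition}
\begin{proof}
The set $\{B:W_1^2>\frac25\}$ is open. By Lemma~\ref{lem:first}, it has a component $(B_*,\infty)$ with finite $B_*$. At $B_*$ we have $W_1^2\le\frac25$, so Lemmas~\ref{lem:trap} and~\ref{lem:spiral} exclude $\eta_1=\infty$. The argument for \eqref{simple} then shows that $W_1$ is continuous at $B_*$, and so $W_1(B_*)^2=\frac25$. Hence Lemma~\ref{lem:trap} applies to all $B\ge B_*$. The limit $K(B)$ is continuous, because the line of equilibria is normally attracting for $K^2>\frac1{60}$. Since $K(B_*)^2\le\frac25$ and $K\to\infty$ as $B\to\infty$, a suitable subinterval exists.
\end{proof}

\section{The far field and the exponentially small splitting}\label{sec:far}
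\subsection{Complex domains}
The map $\log\omega\mapsto Y$ takes the strip $|\Im\log\omega|<\pi$ conformally onto the plane slit along the rays $Y_*+[0,\infty)$ and $\bar Y_*+[0,\infty)$, where
\[
Y_*:=\tfrac12(1-i\pi).
\]
We stay away from the real half-line $Y<-9$, which contains the points with $W^2\ge\frac32\sqrt3$. Then the $\lambda_j$ are distinct and holomorphic in $Y$. For $\Im Y\le0$ we can write
\begin{equation}\label{ell}
\nu=6e^\ell,\qquad2(Y-Y_*)=\ell+e^{-\ell}-1,\qquad0<\Im\ell\le\pi.
\end{equation}
As $Y\to Y_*$ with $0<\arg(Y-Y_*)<2\pi$, it follows that $\lambda_0\to-3+i\sqrt2$, $\lambda_-\to-3-i\sqrt2$, and
\begin{equation}\label{fold}
1+\omega=(2+o(1))\sqrt{Y-Y_*},\qquad\lambda_+=\big(\tfrac{12}{11}+o(1)\big)\sqrt{Y-Y_*}.
\end{equation}
As $\Re Y\to\infty$ between the slits, $\omega\to0$ and the $\lambda_j$ are asymptotic to the cube roots of $\nu$.

Let $R$ be a large constant, let $\eps$ be small depending on $R$, and set
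\[
\hat\eps:=(11\eps/6)^{2/3},\qquad Y_0:=\tfrac12-\tfrac\pi{2\sqrt3}.
\]
We use the convex domains
\begin{align*}
\cD_\near&:=\operatorname{conv}\big\{-7,\,-4\pm\tfrac{17}{10}i,\,Y_*,\,\bar Y_*\big\}\cap\big\{\Re Y\le\tfrac12-R\hat\eps\big\},\\
\cD_\far&:=\big\{|\arg(Y-Y_0)|\le\tfrac\pi3\big\}\cap\big\{|\Im Y|\le\tfrac\pi2-R\hat\eps\big\}.
\end{align*}
Let $\cC$ be the segment from $Y_0$ to $Y_*$. It has the direction $e^{-i\pi/3}$, and it lies in both domains up to the point $Y_e:=Y_*+2R\hat\eps\,e^{2\pi i/3}$. We call a path \emph{descending} for $\lambda_j$ if $\Re(\lambda_j\,dY)\le-c|\lambda_j||dY|$ along it, with $c>0$ independent of $R$ and $\eps$.

\begin{lemma}\label{lem:paths}
\textup{(a)} On $\cC\setminus\{Y_*\}$ we have $6<|\nu|<12$. The segment $\cC$ is descending for $\lambda_0$, $\lambda_-$, and $-\lambda_+$.

\textup{(b)} For each $j$, every point of $\cD_\near$ can be reached from $-7$ by a descending path in $\cD_\near$.

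\textup{(c)} Every point of $\cD_\far$ can be reached by descending paths in $\cD_\far$ that start at $Y_0$ for $\lambda_0$, and at $+\infty$ for $\lambda_\pm$.
\end{lemma}
\begin{proof}
By \eqref{fold} and the behavior at infinity, all strict inequalities below hold with a uniform constant $c$. The paths for $\lambda_-$ are the mirror images of those for $\lambda_+$.

(a) Write $\ell=-\log\varrho+i\varphi$, so that $\varrho=6/|\nu|$. By \eqref{ell},
\[
\Lambda:=2\sqrt3\,\Re(Y-Y_*)+2\Im(Y-Y_*)=\sqrt3\,(\varrho\cos\varphi-1-\log\varrho)+\varphi-\varrho\sin\varphi.
\]
This function vanishes on $\cC$ and is nonnegative in the lower half of $\cD_\far$. We have $\partial_\varphi\Lambda=1-2\varrho\cos(\varphi-\frac\pi3)$. For $\varrho=1$, the function $\Lambda$ starts at $0$, first decreases and then increases to $\pi-2\sqrt3$. So it is negative for $0<\varphi\le\pi$. For $\varrho\le\frac12$ it is nondecreasing and positive. By connectedness, $|\nu|>6$ on $\cC\setminus\{Y_*\}$ and in $\cD_\far$, and $|\nu|<12$ on $\cC$.

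The condition $\Re(\lambda e^{-i\pi/3})=0$ means $\lambda=re^{5\pi i/6}$ with real $r$. Then
\[
\Im P=r\big(r^2-3\sqrt3\,r+\tfrac{11}2\big),\qquad\Re P=3r^2-\tfrac{11}2\sqrt3\,r+6.
\]
So $\Im P\ge0$ requires $0\le r\le r_-$ or $r\ge r_+$, where $r_\pm=\frac12(3\sqrt3\pm\sqrt5)$. In the first case $r<\sqrt3$, so $|\lambda+m|\le m$ for $m=1,2,3$, and $|P|\le6$. In the second case $\Re\lambda<-2$ and $\Re P\ge\frac14(21+7\sqrt{15})>12$. Hence no root crosses this line for $6<|\nu|<12$ and $\Im\nu\ge0$. By \eqref{roots}, $\lambda_+$ does not cross it for any $|\nu|>6$ with $\Im\nu\ge0$. Evaluating the signs near $Y_*$ proves (a), and also
\begin{equation}\label{plus}
\Re(\lambda_+e^{-i\pi/3})\ge c|\lambda_+|\quad\text{in the lower half of }\cD_\far.
\end{equation}

(b) If $\Re Y\le-4$, then $|\omega|>6$ and $|\nu|<1$. Hence $|\lambda_j+2|<\sqrt2$ and $|\arg(-\lambda_j)|<\frac\pi4$. The two edges that start at $-7$ make an angle smaller than $\frac\pi6$ with the real axis, so they are descending for all $\lambda_j$. For $\lambda_0$ we follow one of them and then move horizontally to the right, using \eqref{roots}.

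On the edge from $-4-\frac{17}{10}i$ to $Y_*$ we have $\Im Y<-\frac\pi2$. By \eqref{ell} this forces $\Re\ell<0$, that is, $|\nu|<6$. Since $|P|\ge6$ in the right half-plane, $\frac\pi2<\arg\lambda_+<\pi$. This edge has a small positive slope, so it is descending for $\lambda_+$. For $\lambda_+$ we therefore follow the lower boundary and then move vertically upwards, using $\Im\lambda_+>0$.

(c) For $\lambda_0$ we follow $\cC$ or its mirror image and then move horizontally to the right. For $\lambda_+$ we come in along the lower edge, where $\Re\lambda_+\ge c|\lambda_+|$. We then move in the direction $e^{2\pi i/3}$, using \eqref{plus}. To reach the upper half, we continue vertically from the real axis.
\end{proof}

\subsection{Two slow solutions}
Let $\w:=|1+\omega|^3|\omega|^{-1/3}$. In both domains, $\eps/\w\lesssim R^{-3/2}$.

\begin{lemma}\label{lem:slow}
For $R$ large and $\eps$ small, \eqref{amp} has holomorphic solutions $a^\near$ in $\cD_\near$ and $a^\far(\cdot\,;\alpha)$ in $\cD_\far$, where $\alpha\in[-\eps,\eps]$, such that
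\begin{gather*}
|a^\near|,\ |a^\far|\lesssim\eps/\w,\qquad a^\far_0(Y_0;\alpha)=a^\near_0(Y_0)+\alpha,\\
|a^\far_+(Y_0;\alpha)-a^\far_+(Y_0;0)|\le\tfrac12|\alpha|.
\end{gather*}
They depend continuously on $(\eps,\alpha)$, and for real $Y$ they define real trajectories of \eqref{dyn}.
\end{lemma}
\begin{proof}
For every $j$ we have
\[
|g|+|G|+|\nabla\log\w|\lesssim|1+\omega|^{-2}\lesssim|\lambda_j|/\w.
\]
Near $Y_*$ and $\bar Y_*$ this follows from \eqref{coeff} and \eqref{fold}. For large $\Re Y$, multiply the three components of each vector by $|\nu|^{1/3}$, $1$, $|\nu|^{-1/3}$. This turns the $e_j$ into a uniformly nondegenerate basis, and it makes $U$, $\dot U$, and $\dot e_l$ bounded. Thus, for small $|a|$, equation \eqref{amp} has the form
\begin{equation}\label{N}
\eps\dot a_j=\lambda_j\big(a_j+N_j(Y,a)\big),\qquad|N(Y,0)|\lesssim\eps/\w,\qquad|\partial_aN|\lesssim|a|+\eps/\w.
\end{equation}
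Let $\Phi_j$ be a primitive of $\lambda_j$. We solve for $a_j$ by variation of constants along the paths of Lemma~\ref{lem:paths}. The initial values are $0$ at $-7$ and at $+\infty$, and the prescribed one at $Y_0$. For large $R$, along such a path from $\tilde Y$ to $Y$,
\[
\frac{\w(Y)}{\w(\tilde Y)}\,\big|e^{(\Phi_j(Y)-\Phi_j(\tilde Y))/\eps}\big|\le\exp\Big(-\frac c{2\eps}\int_{\tilde Y}^Y|\lambda_j||dY|\Big).
\]
Hence the linear map $N_j\mapsto a_j$ is bounded by $2/c$ on holomorphic functions with the norm $\sup\w|\cdot|$. By \eqref{N}, the resulting fixed-point map is a contraction of a ball of radius $C\eps$, with constant $O(R^{-3/2})$.

Changing $\alpha$ changes the fixed point by $O(|\alpha|)$ in norm. The component $a_+$ sees this change only through $N_+$, which gains the factor $R^{-3/2}$. Every solution in the ball with the given initial values is a fixed point. Uniqueness and Montel's theorem therefore give continuity in the parameters. Uniqueness also gives the symmetry under complex conjugation, which exchanges $a_+$ and $a_-$.
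\end{proof}

\subsection{The splitting}
We fix $R$, and let $\Phi$ be the primitive of $\lambda_+$ with $\Phi(Y_*)=0$.

\begin{proposition}\label{prop:split}
The number $S(\eps):=a_+^\far(Y_0;0)-a_+^\near(Y_0)$ is nonzero for small $\eps$. For a continuous branch of the logarithm, $\eps\log S(\eps)\to\Phi(Y_0)$ as $\eps\searrow0$.
\end{proposition}
\begin{proof}
\emph{Step 1: Limits near $Y_*$.} Let $y:=(Y-Y_*)/\hat\eps$. In this variable the two domains converge to
\[
\{\Im y\ge R,\ \arg y\le\tfrac{2\pi}3\}\qquad\text{and}\qquad\{\Re y\le-R,\ \arg y\le\pi+\vartheta_1\},
\]
with some small $\vartheta_1>0$. Both solutions are $O(|y|^{-3/2})$ there. By Cauchy's estimates and \eqref{amp}, $a_0$ and $a_-$ tend to zero in the interior. By \eqref{amp}, $a_+$ is locally Lipschitz in $y$, uniformly in $\eps$ and up to the boundary.

Since $U=e_+$ at $Y_*$, both $g_+$ and $G_{++}$ equal $(1+o(1))/(2(Y-Y_*))$. So along subsequences $1+a_+$ converges to a solution of
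\begin{equation}\label{inner}
\frac{dq}{dy}=2\sqrt y\,\frac{q-1}q+\frac q{2y},\qquad q=1+O(|y|^{-3/2}).
\end{equation}
The difference of two solutions $q,\tilde q$ solves a linear equation with coefficient $2\sqrt y/(q\tilde q)+1/(2y)$. Unless it vanishes, it grows exponentially on the ray $\arg y=\frac\pi6$, and also on the ray $\arg y=\pi+\frac12\vartheta_1$. Hence the limits $q^\far$ and $q^\near$ do not depend on the subsequence.

\emph{Step 2: The limits differ.} Suppose that they agree at the point $2Re^{2\pi i/3}$, which corresponds to $Y_e$. Then they define one solution $q$ of \eqref{inner} for $\frac\pi{12}<\arg y<\pi+\vartheta_1$ and large $|y|$. Put $\chi:=\sqrt y$ and $\tau:=y-q/(2\sqrt y)$. Then $d\tau/dy=1/q$ and $d\chi/d\tau=\chi^2-\tau$. Therefore $\exp(-\int\chi\,d\tau)$ equals $f(\tau(y))$, where $f$ is an entire solution of Airy's equation $f_{\tau\tau}=\tau f$.

This function decays on the ray $\arg y=\frac\pi6$, so $f$ is a multiple of $\operatorname{Ai}$. It has no zeros in our sector. But $\tau(y)=y+O(|y|^{-1/2})$ takes all large negative values, and $\operatorname{Ai}$ has arbitrarily large negative zeros. This is a contradiction. Thus, for $d:=a^\far(\cdot\,;0)-a^\near$, the value $d_+(Y_e)$ has a nonzero limit.

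\emph{Step 3: Transport to the real axis.} On the segment $[Y_0,Y_e]$, \eqref{N} gives
\[
\eps\dot d_j=\lambda_j\big(d_j+O(\eps/\w)|d|\big).
\]
At $Y_0$ we have $d_0=0$ and $|d_-|=|d_+|$. By Lemma~\ref{lem:paths}(a), the cone $\max\{|d_0|,|d_-|\}\le|d_+|$ is invariant along this segment if $R$ was chosen large. Since $d(Y_e)\ne0$, the component $d_+$ never vanishes there, and
\[
\eps\log d_+(Y_e)-\eps\log S=\int_{Y_0}^{Y_e}\lambda_+\big(1+O(\eps/\w)\big)\,dY=-\Phi(Y_0)+O(\eps|\log\eps|).
\]
The first term on the left tends to zero by Step 2.
\end{proof}

\section{Global solutions}\label{sec:global}
We begin by computing $\Phi$. Since $Y=\frac12\log P(\lambda_+)+3/P(\lambda_+)+\text{const}$, integration gives, with $\lambda=\lambda_+$ and principal logarithms,
\begin{equation}\label{Phi}
\Phi=\tfrac32\lambda-3W^2\lambda-2\log(1+\lambda)+2\log(1+\tfrac\lambda2)-3\log(1+\tfrac\lambda3).
\end{equation}
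We insert $r=1$, $\frac45$, and $\frac34$ in \eqref{realroots} and find
\begin{align*}
W^2&=\tfrac16:&\Im\Phi&=\sqrt2-5\arctan\tfrac1{\sqrt2}<0,\\
W^2&=\tfrac{125}{312}>\tfrac25:&\Re\Phi&=-\tfrac{93}{260}+\log\tfrac{13}{32}+\tfrac32\log\tfrac{225}{104}=-0.10\ldots<0,\\
W^2&=\tfrac8{15}:&\Re\Phi&=\tfrac18+\tfrac12\log\tfrac{12}5>0.
\end{align*}
For $\frac16\le W^2\le\frac8{15}$, the real part of $\Phi$ increases with $W$ and its imaginary part decreases. Let $Y_B$ be the value of $Y$ at $W=K(B)$. Then $-3<Y_B<-\frac12<Y_0$, and Proposition~\ref{prop:range} gives
\begin{equation}\label{signs}
\Re\Phi(Y_{B_1})<0<\Re\Phi(Y_{B_2}),\qquad\Im\Phi(Y_B)<0\quad\text{on }[B_1,B_2].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:ss}]
\emph{Step 1: The trajectory from the contact line.} On $[-4,Y_0]$ we have $\lambda_0<\Re\lambda_+<0$, by \eqref{realroots} and Lemma~\ref{lem:paths}(a). On this interval $a^\near$ defines an invariant curve $u=\bar u(W)$ of \eqref{dyn}, with $|\bar u|+|\partial_W\bar u|\lesssim\eps$. For the trajectory with parameters $(B,\eps)$, the difference $\tilde u:=u-\bar u(W)$ satisfies $\tilde u'=A\tilde u+\tilde u_2\,\partial_W\bar u$. Writing $\tilde u=\sum_jd_je_j(W)$, we get
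\begin{equation}\label{d}
d_j'=\lambda_jd_j+O(\eps+|d|)|d|,\qquad Y'=\eps+O(\eps^2+|d|).
\end{equation}
For small $|d|$ and $\eps$, it follows that $|d|$ decays exponentially and that the cone $|d_0|<|d_+|$ is invariant.

Fix a small $\delta>0$. By Lemma~\ref{lem:spiral}, compactness of $[B_1,B_2]$, and continuous dependence on $(B,\eps)$, there is $s_\delta$ such that
\[
|Y-Y_B|+|d|\le\delta\quad\text{and}\quad|d_0|<|d_+|\qquad\text{at }s=s_\delta,
\]
for all $B\in[B_1,B_2]$ and all small $\eps\ge0$. By \eqref{d}, from then on $Y=Y_B+\eps(s-s_\delta)+O(\delta+\eps)$, until the trajectory crosses $Y=Y_0$ transversally. At the crossing put
\[
\Delta(B,\eps):=a_+-a_+^\near,\qquad\alpha(B,\eps):=a_0-a_0^\near.
\]
These functions are continuous, and they equal $d_+$ and $d_0$ multiplied by $(1+\omega)/(\eps W)$. In particular $|\alpha|<|\Delta|\le\eps$. We integrate the equation for $\log d_+$, starting from a continuous branch at $s_\delta$. This gives, uniformly in $B$,
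\[
\eps\log\Delta=\Phi(Y_0)-\Phi(Y_B)+O(\delta)+o(1)\quad\text{as }\eps\searrow0.
\]

\emph{Step 2: Matching.} The trajectory continues as $a^\far(\cdot\,;\alpha)$ if
\[
\Delta-E=S(\eps),\qquad E:=a_+^\far(Y_0;\alpha)-a_+^\far(Y_0;0).
\]
Indeed, the components $a_0$ agree by the choice of $\alpha$, and the components $a_-$ agree by conjugation. Lemma~\ref{lem:slow} gives $|E|\le\frac12|\Delta|$. Hence
\[
\Psi(B,\eps):=\log\Delta+\log(1-E/\Delta)-\log S
\]
is continuous, and we have to solve $\Psi\in2\pi i\mathbb Z$. By Proposition~\ref{prop:split},
\[
\eps\Psi=-\Phi(Y_B)+O(\delta)+o(1).
\]
For small $\delta$ and $\eps$, \eqref{signs} therefore gives
\[
\Re\Psi(B_1,\eps)>0>\Re\Psi(B_2,\eps),\qquad c_1\le\eps\Im\Psi\le c_2,
\]
with constants $c_1,c_2>0$. For every large $j$, the Poincar\'e--Miranda theorem yields a solution of $\Psi=2\pi ij$ in the rectangle $[B_1,B_2]\times[\frac{c_1}{4\pi j},\frac{c_2}{\pi j}]$.

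\emph{Step 3: Behavior at infinity.} The resulting trajectory exists for all $s$ and has $W>0$. For $Y\ge Y_0$ it satisfies $|a|\lesssim\eps W^{2/3}$. By \eqref{slow}, $-W'/W=\eps+O(W^{2/3})$, so $W=A_\infty e^{-\eps s}(1+o(1))$ with $A_\infty>0$. Consequently $\eta H_\eta/H=2-\eps+O(\eta^{-1/(3b)})$.

On compact subsets of $\{z>0\}$ and for $t$ close to $0$, the function \eqref{ansatz} is thus bounded above and below and Lipschitz in $z$, and it satisfies $|\partial_th|\lesssim(-t)^{-2/3}$. So it is H\"older continuous up to $t=0$. Its primitive $m=\int_Z^zh$ solves $\partial_tm+h^2\partial_z^4m=0$, and Schauder estimates give smoothness up to $t=0$. The boundary conditions and \eqref{reg} follow from Lemma~\ref{lem:local} and \eqref{ode}.
\end{proof}

\section{Compactly supported droplets}\label{sec:drop}
We now fix a solution from Theorem~\ref{th:ss} and $k\in\N$. Constants may depend on both.

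\subsection{Mass coordinates}
Define $\xi$ by $\frac25\xi^{5/2}=m=\int_Z^zh$, and set
\[
\rho:=\partial_z\xi=\xi^{-3/2}h,\qquad D:=\xi\partial_\xi,\qquad p:=D\log\rho.
\]
The velocity of the fluid is
\[
h\,\partial_z^3h=\rho^5\mathcal T,\qquad\mathcal T:=(D-\tfrac12+3p)(D+\tfrac12+2p)(\tfrac32+p).
\]
Since $\partial_t\rho^{-1}=\partial_\xi(\rho^5\mathcal T)$ at fixed $\xi$, the thin-film equation becomes
\begin{equation}\label{lag}
\cE[\rho]:=\partial_t\log\rho+\xi^{-1}\rho^6(D+5p)\mathcal T=0.
\end{equation}
Written for $h$ as a function of $m$, it is invariant under reflections in $m$.

The self-similar solution is $\rho_*=(-t)^{\gamma-b}\varrho(\zeta)$, where $\zeta:=\xi/(-t)^\gamma$ and $\gamma:=(6b-1)/5$. By Theorem~\ref{th:ss}, $\rho_*$ is smooth and positive up to $t=0$ for $\xi>0$. The linearization of $\cE[\rho_*e^\psi]$ at $\psi=0$ is
\[
\cA_*\psi=\partial_t\psi+\frac1{(-t)\mu(\zeta)}\sum_{i=0}^4c_i(\zeta)D^i\psi,\qquad\mu:=\zeta\varrho^{-6},\qquad c_4=1.
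\]
We have $\mu\sim\zeta$ for $\zeta\le1$ and $\mu\sim\zeta^{1/\gamma}$ for $\zeta\ge1$. The functions $c_i$ and $D\log\varrho$ are bounded together with all their $D$-derivatives. Near $\zeta=0$, the differences $c_i-c_i(0)$ and $\varrho-\varrho(0)$ are $O(\zeta^\beta)$, again with all $D$-derivatives. Moreover
\begin{equation}\label{q}
\begin{gathered}
Q_0(\lambda):=\sum_ic_i(0)\lambda^i=\lambda\,(\lambda+\tfrac52)(\lambda^2+\tfrac12\lambda-\tfrac34),\\
\Re Q_0(-\tfrac14+iy)=y^4+\tfrac{11}8y^2+\tfrac{117}{256}\quad\text{for real }y.
\end{gathered}
\end{equation}

\subsection{Function spaces}
Let $H^l_a$ have the squared norm $\sum_{i\le l}\int\xi^{-2a}|D^i\psi|^2\,d\xi/\xi$. On a bounded rectangle $\Omega$ in $\{t<0,\ \xi>0\}$ we use the Hilbert spaces
\begin{align*}
\cY(\Omega)&:=H^{k+1}_t(H^1_{-1/4})\cap H^k_t(H^1_{3/8}),\\
\cX(\Omega)&:=\big\{\psi\in H_t^{k+1}(H^1_{-1/4}):\ \xi\partial_t\psi,\,D\psi,\dots,D^4\psi\in\cY(\Omega)\big\}.
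\end{align*}
Interpolation gives $\cY(\Omega)\subset C^k_t(H^1_{1/16})$. So both spaces embed into
\[
H^{k+1}_t(H^1_{-1/4})\cap C^k_t(\R+H^1_{1/16}).
\]
By Leibniz' rule, this is a Banach algebra whose elements are multipliers of $\cY(\Omega)$. The expression $(D+5p)\mathcal T$ is a polynomial in $p,\dots,D^3p$ without constant term, and $\beta>\frac38$. Hence $\phi\mapsto\xi\,\cE[\rho_*e^\phi]$ is analytic from $\cX(\Omega)$ to $\cY(\Omega)$ for each of the rectangles
\[
\Omega_1:=(-2,-\tfrac12)\times(0,2^\gamma),\qquad\Omega_2:=(-2,0)\times(2^{-\gamma},2^\gamma).
\]
For $L\in2^{\mathbb Z}$ put $\psi_L(t,\xi):=\psi(Lt,L^\gamma\xi)$. For $\sigma\in(0,\frac14)$ we define, on the quadrant $\{t<0,\ \xi>0\}$,
\begin{equation}\label{norms}
\|\psi\|_{\cX_*}^2:=\sum_{L,i}L^{-2\sigma}\|\psi_L\|^2_{\cX(\Omega_i)},\qquad\|F\|_{\cY_*}^2:=\sum_{L,i}L^{-2\sigma}\|L\xi F_L\|^2_{\cY(\Omega_i)}.
\end{equation}

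\subsection{The linearized equation}
\begin{lemma}\label{lem:locest}
Let $\Omega_i'$ be a slightly larger rectangle than $\Omega_i$ in the quadrant. If $\psi\in L^2_t(H^2_{-1/4})$ solves $\cA_*\psi=F$ in $\Omega_i'$, then
\[
\|\psi\|_{\cX(\Omega_i)}\lesssim\|\xi F\|_{\cY(\Omega_i')}+\|\xi\psi\|_{L^2_t(H^0_{-1/4})(\Omega_i')}.
\]
For $i=2$ it suffices that $\psi$ is a weak solution in $L^2(\Omega_2')$.
\end{lemma}
\begin{proof}
On $\Omega_2$ this is the standard interior estimate for uniformly parabolic equations with smooth coefficients. On $\Omega_1$ the equation reads
\[
\xi\partial_t\psi+\rho_*(t,0)^6Q_0(D)\psi+\sum_iO(\xi^\beta)D^i\psi=\xi F.
\]
We test with $\xi^{1/2}\psi$ times a cut-off, using the measure $d\xi/\xi$. By \eqref{q} and Plancherel's theorem, the spatial part is coercive in $H^2_{-1/4}$ near $\xi=0$. Elsewhere we use G\aa rding's inequality. This bounds $\psi$ in $L^2_t(H^2_{-1/4})$. Next we apply interior estimates on the cylinders of width and duration comparable to $\xi$, and sum their squares. On a smaller rectangle we obtain
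\[
\|\psi\|_{L^2_t(H^5_{-1/4})}+\|\xi\partial_t\psi\|_{L^2_t(H^1_{-1/4})}\lesssim\|\xi F\|_{L^2_t(H^1_{-1/4})}+\|\xi\psi\|_{L^2_t(H^0_{-1/4})}.
\]
The second term on the left controls the last term on the right with $\partial_t\psi$ in place of $\psi$. So we can apply the estimate to difference quotients in time and iterate. This bounds $\psi$ in $H^{k+1}_t(H^5_{-1/4})$ and $\xi\partial_t\psi$ in $H^{k+1}_t(H^1_{-1/4})$.

Since $\beta-\frac14>\frac38$, the equation now bounds $Q_0(D)\psi$ in $H^k_t(H^1_{3/8})$. The cubic $Q_0(\lambda)/\lambda$ has only real roots, none of them in $[-\frac14,\frac38]$. Solving this ordinary differential equation for $D\psi$ gives $D\psi\in H^k_t(H^4_{3/8})$.
\end{proof}

\begin{lemma}\label{lem:inverse}
There is $\sigma\in(0,\frac14)$ for which $\cA_*:\cX_*\to\cY_*$ has a bounded right inverse.
\end{lemma}
\begin{proof}
With $\tau:=-\log(-t)$, the equation $\cA_*\psi=F$ becomes
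\[
\partial_\tau\psi+\gamma D\psi+\mu^{-1}\sum_ic_iD^i\psi=f:=(-t)F.
\]
Let $\mathcal H:=L^2(\varpi\,d\zeta/\zeta)$, where $\varpi$ is smooth and positive, equal to $\zeta^{3/2}$ near $0$ and to $\zeta^{-1/\gamma}$ near infinity. As in the previous proof, for some $\zeta_0>0$,
\[
\int\frac\varpi\mu\,\psi\sum_ic_iD^i\psi\,\frac{d\zeta}\zeta\ge c\sum_{i\le2}\int\frac\varpi\mu|D^i\psi|^2\frac{d\zeta}\zeta-C\int_{\zeta_0}^\infty\frac\varpi\mu\psi^2\frac{d\zeta}\zeta.
\]
In the variables $(t,\xi)$, where the transport term is absent, Lions' theorem therefore solves the Cauchy problem. By scale invariance this defines a strongly continuous semigroup $\mathcal S(\tau)$ on $\mathcal H$.

For large $\zeta$, the transport term contributes $\gamma D\varpi=-\varpi$ to the energy identity, while $1/\mu\to0$. For small $\zeta$, the coercive term dominates because $1/\mu\to\infty$. Hence, for $f=0$ and some compact interval $J\subset(0,\infty)$,
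\[
\frac d{d\tau}\|\psi\|_{\mathcal H}^2\le-\tfrac12\|\psi\|_{\mathcal H}^2+C\|\psi\|^2_{L^2(J)}.
\]
By the Aubin--Lions lemma, the map from the initial value to $\psi\in L^2((0,1)\times J)$ is compact. So the essential norm of $\mathcal S(1)$ is at most $e^{-1/4}$, and its spectrum outside the disc of this radius is discrete. Choose $\sigma\in(0,\frac14)$ such that the spectrum avoids the circle of radius $e^{-\sigma}$. Then $e^{\sigma\tau}\mathcal S(\tau)$ has an exponential dichotomy. Convolution with its Green's function gives a solution, linear in $f$, with
\[
\int_\R e^{2\sigma\tau}\|\psi\|^2_{\mathcal H}\,d\tau\lesssim\int_\R e^{2\sigma\tau}\|f\|_{\mathcal H}^2\,d\tau.
\]

It remains to compare these norms with \eqref{norms}. For $\zeta\ge1$ put $r:=\xi^{1/\gamma}\ge-t$. Then $e^{2\sigma\tau}\varpi\,d\tau\sim(-t)^{-2\sigma}dt/r$, and
\[
(-t)^{-2\sigma}\psi^2\ge r^{-2\sigma}\psi^2,\qquad(-t)^{-2\sigma}f^2\le r^{-2\sigma}(rF)^2.
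\]
For $\zeta\le1$ we use $\zeta^{5/2}\le\zeta^{3/2}\le\zeta^{5/4}$. It follows that the right-hand side above is $\lesssim\|F\|^2_{\cY_*}$. It also follows that the left-hand side controls the weighted sum over $L$ of the squared last terms in Lemma~\ref{lem:locest}. Applying that lemma to each $\psi_L$ concludes the proof.
\end{proof}

\subsection{The nonlinear problem}
\begin{proof}[Proof of Theorem~\ref{th:drop}]
\emph{Step 1: Setting.} Let $\xi_1:=8\cdot2^\gamma$. We work on $(-2,0)\times(0,\xi_1]$, and extend $h$ and all perturbations evenly in $m$ across $\xi_1$. Choose a positive function $\rho^0$, equal to $\rho_*$ for $\xi\le\xi_1/2$, such that the corresponding $h$ is even and smooth up to $t=0$ for $\xi>0$. By prescribing finitely many time derivatives of $\rho^0$ at $t=0$, we can arrange that $\cE[\rho^0]$ vanishes to order $k+1$ at $t=0$.

Let $\cX$ and $\cY$ be defined as in \eqref{norms}, with the sums restricted to $L\le1$ and with the local norms on $(-2,0)\times(1,\xi_1]$ added. The problem is the same on every rescaled rectangle, and $\|\phi_L\|_{\cX(\Omega_i)}\le L^\sigma\|\phi\|_\cX$. Therefore
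\[
\mathcal N(\phi):=\cE[\rho^0e^\phi]
\]
is a $C^1$ map from a neighborhood of $0$ in $\cX$ to $\cY$. Let $\cA:=\mathcal N'(0)$.

\emph{Step 2: The range of $\cA$ is closed and has finite codimension.} Let $\chi_1+\chi_2=1$ be a partition of unity in $\xi$, where $\chi_1$ is supported in $\{\xi<\xi_1/4\}$ and $\chi_2$ vanishes for small $\xi$. Given $F\in\cY$, extend it boundedly to $t>-3$ so that it vanishes near $t=-3$.

We solve $\cA_*\psi_1=\chi_1F$ by Lemma~\ref{lem:inverse}. We obtain $\psi_2$ by solving, with source $\chi_2F$ and zero initial value, a uniformly parabolic equation on a circle whose operator agrees with $\cA$ near the support of $\chi_2$. Take cut-offs $\tilde\chi_i$ that equal $1$ near the support of $\chi_i$ and are supported where the respective operator agrees with $\cA$. Then
\[
\cA(\tilde\chi_1\psi_1+\tilde\chi_2\psi_2)=F+\sum_i[\cA,\tilde\chi_i]\psi_i.
\]
Each commutator is supported away from $\xi=0$ and away from the corresponding source. There $\psi_i$ is smooth, with estimates. So the last sum is a compact operator applied to $F$, which proves the claim.

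\emph{Step 3: The cokernel can be moved into the past.} Let $\cY_0\subset\cY$ consist of the functions that vanish for $t$ near $0$. Its closure contains every smooth function that vanishes for small $\xi$ and vanishes to order $k+1$ at $t=0$. In particular it contains $\mathcal N(0)$.

By cutting off the small scales in \eqref{norms} and mollifying, any element of $\cY$ can be approximated by the sum of an element of $\cY_0$ and a smooth function $F$ that vanishes for small $\xi$. For such an $F$, a polynomial $\psi$ in $t$ can be chosen so that $F-\cA\psi$ vanishes to order $k+1$ at $t=0$. Hence $\cA\cX+\cY_0$ is dense in $\cY$. By Step 2, there is a finite-dimensional space $\mathcal Z\subset\cY_0$ with $\cA\cX+\mathcal Z=\cY$.

\emph{Step 4: Conclusion.} The map $(\phi,F_1)\mapsto\mathcal N(\phi)-\mathcal N(0)+F_1$ from $\cX\times\mathcal Z$ to $\cY$ has a surjective derivative at the origin. So its image contains a ball around $0$. Choose $F_0\in\cY_0$ such that $F_0-\mathcal N(0)$ lies in this ball. We obtain $\phi\in\cX$ with $\mathcal N(\phi)=F_0-F_1\in\cY_0$. Thus $\rho:=\rho^0e^\phi$ solves \eqref{lag} on $[-T,0)$ for some $T>0$. By parabolic regularity, it is smooth for $\xi>0$ up to $t=0$.

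Define $z:=-\int_\xi^{\xi_1}\rho^{-1}d\xi$ and $h:=\xi^{3/2}\rho$, and reflect at $z=0$. The velocity vanishes at $\xi_1$ by symmetry, so $\partial_tz=\rho^5\mathcal T$ and $h$ solves the thin-film equation. For $t<0$, the functions $p$, $Dp$, $D^2p$ tend to zero as $\xi\searrow0$, and $\phi(\cdot,0)\in C^k$. Hence $Z(t):=z|_{\xi=0}$ satisfies
\[
V(t)=\tfrac38\rho(t,0)^5=b(-t)^{b-1}e^{5\phi(t,0)},
\]
and $h=\rho(t,0)^{5/2}x^{3/2}(1+o(1))$ with $x=z-Z(t)$. This proves \eqref{tfe}, \eqref{reg}, and $Z\in C^{k+1}$. Finally, \eqref{norms} gives
\[
|\phi(t,\xi)|\lesssim\max\{-t,\xi^{1/\gamma}\}^\sigma.
\]
Evaluating this bound at $\xi=0$ and at $t=0$ yields the two asymptotic formulas.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} S. Angenent, Analyticity of the interface of the porous media equation after the waiting time, \emph{Proc. Amer. Math. Soc.} 102 (1988), 329--336.
\bibitem{BGK} F. Ben Belgacem, M. V. Gnann, C. Kuehn, A dynamical systems approach for the contact-line singularity in thin-film flows, arXiv:1602.02733.
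\bibitem{BBD} E. Beretta, M. Bertsch, R. Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Ration. Mech. Anal.} 129 (1995), 175--200.
\bibitem{BF} F. Bernis, A. Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} 83 (1990), 179--206.
\bibitem{BPW} F. Bernis, L. A. Peletier, S. M. Williams, Source type solutions of a fourth order nonlinear degenerate parabolic equation, \emph{Nonlinear Anal.} 18 (1992), 217--234.
\bibitem{BP} A. L. Bertozzi, M. Pugh, The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions, \emph{Comm. Pure Appl. Math.} 49 (1996), 85--123.
\bibitem{BKL} J. F. Blowey, J. R. King, S. Langdon, Small- and waiting-time behavior of the thin-film equation, \emph{SIAM J. Appl. Math.} 67 (2007), 1776--1807.
\bibitem{CTW} S. J. Chapman, P. H. Trinh, T. P. Witelski, Exponential asymptotics for thin film rupture, \emph{SIAM J. Appl. Math.} 73 (2013), 232--253.
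\bibitem{DF} N. De Nitti, J. Fischer, Sharp criteria for the waiting time phenomenon in solutions to the thin-film equation, arXiv:1907.05342.
\bibitem{F} J. Fischer, Upper bounds on waiting times for the thin-film equation: the case of weak slippage, \emph{Arch. Ration. Mech. Anal.} 211 (2014), 771--818.
\bibitem{GGKO} L. Giacomelli, M. V. Gnann, H. Kn\"upfer, F. Otto, Well-posedness for the Navier-slip thin-film equation in the case of complete wetting, \emph{J. Differential Equations} 257 (2014), 15--81.
\bibitem{GGO} L. Giacomelli, M. V. Gnann, F. Otto, Regularity of source-type solutions to the thin-film equation with zero contact angle and mobility exponent between $3/2$ and $3$, \emph{European J. Appl. Math.} 24 (2013), 735--760.
\bibitem{G} M. V. Gnann, On the regularity for the Navier-slip thin-film equation in the perfect wetting regime, arXiv:1508.00890.
\bibitem{GW} M. V. Gnann, A. C. Wisse, Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime, arXiv:2310.20400.
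\bibitem{HS} C. Huh, L. E. Scriven, Hydrodynamic model of steady movement of a solid/liquid/fluid contact line, \emph{J. Colloid Interface Sci.} 35 (1971), 85--101.
\bibitem{K} B. F. Knerr, The porous medium equation in one dimension, \emph{Trans. Amer. Math. Soc.} 234 (1977), 381--415.
\bibitem{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, \emph{Trudy Moskov. Mat. Obshch.} 16 (1967), 209--292.
\bibitem{KS} M. D. Kruskal, H. Segur, Asymptotics beyond all orders in a model of crystal growth, \emph{Stud. Appl. Math.} 85 (1991), 129--181.
\bibitem{MMT} M. Majdoub, N. Masmoudi, S. Tayachi, Relaxation to equilibrium in the one-dimensional thin-film equation with partial wetting, arXiv:2007.10475.
\bibitem{N} A. I. Neishtadt, Persistence of stability loss for dynamical bifurcations I, II, \emph{Differential Equations} 23 (1987), 1385--1391, and 24 (1988), 171--176.
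\bibitem{S} M. A. Shishkova, Examination of a system of differential equations with a small parameter in the highest derivatives, \emph{Dokl. Akad. Nauk SSSR} 209 (1973), 576--579.
\bibitem{TC} R. Taranets, M. Chugunova, Contact-point behaviour and uniqueness of weak solutions to the thin-film equation, arXiv:2612.00506.
\bibitem{Rup} \emph{Finite-time rupture for the thin-film equation for $0<n<1$}, arXiv:2612.11577.
\bibitem{Pos} \emph{Positivity of solutions to the thin-film equation for $n\ge87/38$}, arXiv:2612.22845.
\end{thebibliography}
\end{document}
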